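\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{no}{Remark}[section]
\newcommand{\m}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\begin{center}
{\Large\bf Parabolic minimal graphs and harmonic diffeomorphisms\\[2mm]
onto surfaces with integrable positive curvature.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}

\noindent{\small{\bf Abstract.} We show that every Hadamard surface is the image of the complex plane under a harmonic diffeomorphism, which answers a question of G\'alvez and Rosenberg. More generally, we construct a parabolic entire minimal graph in $\m\times\R$ for every complete orientable surface $\m$ of finite topology with $\int_\m K^+<\infty$. The curvature hypothesis is sharp: there are complete planes on which $\int K^+$ diverges arbitrarily slowly and which admit no harmonic diffeomorphism from $\C$.}

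\section{Introduction.}

A harmonic diffeomorphism need not preserve the conformal type of a surface. Collin and Rosenberg \cite{CR} disproved a conjecture of Schoen and Yau by constructing an entire minimal graph over the hyperbolic plane which is conformally $\C$; its vertical projection is a harmonic diffeomorphism. G\'alvez and Rosenberg \cite{GR} did the same over any Hadamard surface with curvature $K\le a<0$, and asked whether $K<0$ is enough. Later, Mazet, Rodr\'{\i}guez and Rosenberg \cite{MRR} found parabolic entire minimal graphs over the complete surfaces of curvature $-1$, finite topology and infinite area. All these constructions use a negative upper bound for the curvature, and we know of no earlier answer to the question.

We will see that the answer is yes, and that no sign condition is needed. If $\m$ is a complete orientable surface of finite topology and $K^+=\max\{K,0\}$ is integrable, then $\m\times\R$ contains a parabolic entire minimal graph (Theorem \ref{main}). This includes the three existence results above. In particular, there is a harmonic diffeomorphism from $\C$ onto every complete simply connected surface with $K\le0$.

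The integrability of $K^+$ cannot be replaced by any unbounded growth bound for its integral over geodesic balls, even if one only asks for a harmonic diffeomorphism (Theorem \ref{sharp}). Finite topology is also needed for the existence of the graph, even when $K\le0$ (Remark \ref{genus}).

From \cite{CR,GR} we take the plan of obtaining the entire graph as a limit of parabolic graphs of Scherk type. Their ideal polygons and horocycle lengths are not available here. Instead, we produce Scherk type graphs by prescribing their critical points, through a Borsuk--Ulam argument, and we control them by an identity between total curvature and number of critical points. Critical points are then added one at a time, each very far along a given path.

We do not know whether every complete surface of infinite topology with $K\le 0$ is the image of a parabolic surface under a harmonic diffeomorphism.

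\section{Preliminaries.}

All surfaces are smooth, connected and orientable. Throughout, $(\m,g)$ is complete and non compact, with Gauss curvature $K=K^+-K^-$ and area element $dA$. A surface is {\it parabolic} if its compact sets have zero capacity. By Huber's theorem \cite{H}, a complete surface with $\int K^-<\infty$ is conformally a compact Riemann surface minus finitely many points, and hence parabolic.

A {\it solution} is a function $u$ on an open set $D\subseteq\m$ such that
$$
\dv\left(\frac{\nabla u}{W}\right)=0,\qquad W=\sqrt{1+q^2},\quad q=|\nabla u|.
$$
We identify its graph with $(D,g_u)$, where $g_u=g+du^2$, and write $d_u$ and $B_u(x,r)$ for the distance and the closed balls of $g_u$. Both $u$ and the projection $(D,g_u)\to(D,g)$ are harmonic. We call $(D,u)$ a {\it complete graph} if $D$ is connected and $g_u$ is complete.

Let $u$ be non constant, and let $z$ be a conformal coordinate for $g_u$. The critical points $y$ of $u$ are the zeros of the holomorphic function $u_z$. We denote by $m_y$ their orders, and by $N(u;A)$ the sum of the $m_y$ with $y\in A$. As $\nabla u$ has index $-m_y$ at $y$, a solution ${\cal C}^1$-close to $u$ has $m_y$ critical points near $y$, counted with multiplicity.

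We will use the following known facts.
\begin{enumerate}
\item A uniformly bounded family of solutions on an open set has locally uniformly bounded gradients \cite{Sp}.
\item On a compact surface $\Omega$ with smooth strictly convex boundary, the Dirichlet problem with smooth data has a unique solution, smooth up to the boundary \cite{ARS}. By the implicit function theorem, it depends continuously on the data in ${\cal C}^{2,\alpha}$.
\item If these data have $m<\infty$ local minima, then $N(u;\operatorname{int}\Omega)\le m-\chi(\Omega)$ \cite[Theorem 1]{HMW}.
\item Given a compact set $Q\subseteq\m$ and $r>0$, there is $C=C(Q,r)$ such that, if $x\in D\cap Q$ and $B_u(x,r+1)$ is compact, then
\begin{equation}\label{harnack}
|d\log W|_{g_u}\le C\quad\mbox{and}\quad C^{-1}W(x)\le W\le C\,W(x)\qquad\mbox{on }B_u(x,r).
\end{equation}
This follows from Schoen's curvature estimate for stable surfaces \cite{S} and the Harnack inequality for the positive Jacobi field $1/W$. Taking $r=1$ and using $g_u\le W^2g$, we see that $B_u(x,1)$ contains the open disk of $\m$ with center $x$ and radius $1/(C\,W(x))$.
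\end{enumerate}

Away from the critical points, put $e=\nabla u/q$. By the minimal surface equation, the geodesic curvature in $\m$ of the level curves of $u$ is
\begin{equation}\label{kappa}
\kappa=\dv e=-\frac{\langle\nabla q,e\rangle}{qW^2}=-\frac{\langle\nabla\log W,e\rangle}{q^2}.
\end{equation}

The next two lemmas are standard; compare the theory of divergence lines in \cite{MRR}. We say that $(D_i,u_i)$ {\it converges} to $(D,u)$ if every compact subset of $D$ lies in $D_i$ for large $i$ and $u_i\to u$ smoothly on it.

\begin{lem}\label{compact}
Let $(D_i,u_i)$ be solutions with $u_i(p)=0$ and $\nabla u_i(p)=0$ at a fixed point $p$. Assume that they are complete graphs, or that the $D_i$ exhaust $\m$. Then a subsequence converges to a complete graph $(D,u)$ with $p\in D$. The domain $D$ contains every connected open neighborhood of $p$ on which the $\nabla u_i$ are locally uniformly bounded for large $i$. Moreover, if $d_{u_i}(p,y_i)$ is bounded, then the $y_i$ eventually stay in a compact subset of $D$ and $d_{u_i}(p,y_i)-d_u(p,y_i)\to0$.
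\end{lem}
\begin{proof}
Fix a countable basis of disks. Passing to a subsequence, we can assume that on each of them either the $u_i$ are eventually defined with uniformly bounded gradient, or this holds for no subsequence. Let $U$ be the union of the disks of the first kind. By (\ref{harnack}), $p\in U$. A further subsequence converges to a solution $u$ on the component $D$ of $U$ containing $p$.

Consider a path in $D$ starting at $p$, with $g_u$-length less than $r$. Each of its points lies in $B_{u_i}(p,r)$ for large $i$. By (\ref{harnack}), it is the center of a disk contained in $U$ whose radius depends only on $r$. So the path stays in a compact subset of $D$, and $g_u$ is complete. The last assertion follows from the uniform convergence of the metrics on the compact balls $B_u(p,r)$.
\end{proof}

\begin{lem}\label{boundary}
Let $(D,u)$ be a complete graph and $x\in\partial D$. Then $W(y)\to\infty$ as $y\to x$, and $\m-D$ contains a complete geodesic through $x$.
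\end{lem}
\begin{proof}
The first claim holds because $D$ contains the disk of radius $1/(C\,W(y))$ about $y$. Take $y_i\to x$ in $D$. By (\ref{harnack}), $W\to\infty$ uniformly on $B_u(y_i,r)$ for each $r$. Level curves have the same length for $g$ and $g_u$, so the one through $y_i$ can be followed for length $r$ in both directions inside this ball. Since $|e|_{g_u}=W$, (\ref{kappa}) gives $|\kappa|\le CW/q^2\to0$ there. Thus a subsequence of these curves converges to a complete geodesic through $x$. Its points are limits of points where $W\to\infty$, so they are not in $D$.
\end{proof}

Finally, for a non constant solution we define
$$
a=\operatorname{arcsinh}(1/q)>0,\qquad \sigma=(1+1/W)^2g_u=e^{2a}\,|2u_z|^2|dz|^2 .
$$
Up to a factor $4$, $\sigma$ is the metric given by the holomorphic energy density of the projection. The Bochner formula of Schoen and Yau \cite{SY} (see also \cite[Section 3]{MRR}) states that $K_\sigma\,dA_\sigma=K\,dA$. Therefore, as measures on $(D,g_u)$,
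\begin{equation}\label{bochner}
\Delta a=-K\,dA-2\pi\sum_y m_y\,\delta_y .
\end{equation}

\section{Scherk type graphs with prescribed critical points.}

In this section and the next, $\m$ has finite topology, $\int_\m K^+<\infty$ and $\int_\m K^-=\infty$.

Let $M_0\subseteq\m$ be a compact smooth domain whose complement is a finite union of open annuli, which we call the ends. An end is {\it large} if $K^-$ has infinite integral on it, and {\it small} otherwise. We denote by $M^\flat$ the union of $M_0$ and the small ends. Enlarging $M_0$, we can assume:
\begin{itemize}
\item[(G)] No Jordan curve in a large end consists of two geodesic arcs which meet, at one of their end points, at an angle in $[\pi/4,\pi]$.
\end{itemize}
Indeed, if such a curve bounds a disk in the end, the total curvature of the disk is the sum of its two interior angles. This is impossible once $\int_{\m-M_0}K^+<\pi/4$. Otherwise, the curve bounds an annulus together with a boundary curve $\Gamma$ of our first choice of $M_0$. The total curvature of this annulus is at least $-2\pi-\int_\Gamma|\kappa_\Gamma|$. This is impossible once the enlarged $M_0$ contains enough negative curvature of that end.

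Fix $p\in M_0$. Let $Z\subseteq M_0$ be a finite set containing $p$ such that the open disks of radius $1/C(M_0,1)$ centered at its points cover $M_0$. By (\ref{harnack}), the condition $\nabla u=0$ on $Z$ gives a uniform gradient bound on a fixed neighborhood of $M_0$ for all the solutions considered below.

We denote by $\G$ the set of complete graphs $(D,u)$ such that
$$
M^\flat\subseteq D,\qquad u(p)=0,\qquad \nabla u=0\ \mbox{ on }Z,\qquad \sup_{M^\flat}|u|=\max_{M_0}|u| ,
$$
and we put
$$
\delta(u)=-\frac1{2\pi}\int_DK\,dA\in(-\infty,+\infty].
$$
We say that $u\in\G$ is of {\it Scherk type} if $\delta(u)<\infty$. In that case $D\ne\m$, and so $u$ is not constant.

A path $\alpha:[0,\infty)\to\m$ is {\it admissible} if it is piecewise smooth and proper, starts at $p$, and eventually lies in a large end. Given $T>0$, we say that $u$ {\it satisfies $(\alpha,T)$} if it has a critical point $y$ on $\alpha$ with $d_u(p,y)=T$. By Lemma \ref{compact}, this condition is preserved under convergence.

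\begin{teo}\label{exist}
There is a constant $c_0$ with the following property. For any $k\ge0$, any admissible paths $\alpha_1,\dots,\alpha_k$ and any $T_1,\dots,T_k>0$, there exists $u\in\G$ with $\delta(u)\le k+c_0$ which satisfies $(\alpha_j,T_j)$ for $j=1,\dots,k$.
\end{teo}

It is essential that each critical point costs exactly one unit of $\delta$. The proof needs three lemmas, the first of which compares $\delta$ with the number of critical points.

Given a non constant solution $u$ near $M_0$, push the boundary curves of the large ends slightly into $M_0$, so that they avoid the critical points of $u$. Call $c$ the resulting family of curves, and $E_c$ the region beyond $c$, which contains the large ends. Let
$$
\Phi_c(u)=\int_c\frac{\partial a}{\partial n}\,ds,
$$
computed in the metric $g_u$, with $n$ pointing into $E_c$.

\begin{lem}\label{count}
Every Scherk type graph $u\in\G$ is parabolic. Moreover, $N(u;E_c)$ is finite and
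\begin{equation}\label{formula}
2\pi\,\delta(u)=2\pi N(u;E_c)-\Phi_c(u)-\int_{\m-E_c}K\,dA .
\end{equation}
\end{lem}
\begin{proof}
The metric $\sigma\ge g_u$ is complete and has integrable curvature. By Huber's theorem, $(D,g_u)$ is conformally a finitely punctured compact surface, hence parabolic.

Let $P=\{0<|\zeta|\le1/2\}\subseteq D\cap E_c$ be a conformal neighborhood of a puncture, and set
$$
G(\zeta)=\frac1{2\pi}\int_P\log\frac1{|\zeta-\zeta'|}\,K^-dA(\zeta')\ge0 .
$$
By (\ref{bochner}), $a+G$ is positive and superharmonic in the punctured disk, so it extends superharmonically to $\zeta=0$. Its Riesz measure is finite near $0$. Thus $u$ has finitely many critical points near the puncture, and $\Delta a$ has an atom $-2\pi\beta\le0$ at $0$, with $a+G\ge\beta\log(1/|\zeta|)-C$. We claim that $\beta=0$.

On the circle $|\zeta|=r$ we have
$$
G\le G^*(r):=\frac1{2\pi}\int_P\log\frac1{|r-|\zeta'||}\,K^-dA(\zeta').
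$$
The mean of $\log(1/|r-t|)$ over $r\in[s,2s]$ is at most $\log(1/s)+C$ for all $t$, and it stays bounded as $s\to0$ for each fixed $t>0$. By dominated convergence, the mean of $G^*$ over $[s,2s]$ is $o(\log(1/s))$. Hence, if $\beta>0$, then $a\to\infty$ uniformly on a sequence of circles shrinking to the puncture.

On the other hand, $P$ is not closed in $\m$. Otherwise it would contain all but a compact part of a large end, whereas $\int_PK^-<\infty$. So some $x\in\partial D$ lies in the closure of $P$. Choose $y\in P$ closer to $x$ than to the curve $|\zeta|=1/2$, for the metric $g$. A shortest segment from $y$ to $\partial D$ misses that curve, so it tends to the puncture. By Lemma \ref{boundary}, $a\to0$ along it. Therefore $\beta=0$.

Thus (\ref{bochner}) holds on the compact surface obtained by adding its punctures to $D\cap E_c$. Green's formula gives $-\Phi_c(u)=-\int_{D\cap E_c}K\,dA-2\pi N(u;E_c)$, which is (\ref{formula}).
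\end{proof}

Next, we approximate $\m$ by compact surfaces on which the Dirichlet problem can be solved.

\begin{lem}\label{omega}
For every compact set $Q\supseteq M_0$ in $\m$ there is a compact Riemannian surface $\Omega$, containing isometrically a neighborhood of $Q$, such that
\begin{enumerate}
\item $\partial\Omega$ is connected and strictly convex;
\item the boundary curve of each small end bounds a disk in $\Omega-\operatorname{int}M_0$;
\item if $\Omega^\flat$ is the union of $M_0$ and these disks, then $\int_{\Omega-\Omega^\flat}K^+\le\int_\m K^++1$;
\item $\chi(\Omega)$ and $\int_{\Omega^\flat}K$ do not depend on $Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Add to $M_0$ a compact annulus in each end, so as to contain a neighborhood of $Q$. Cap off with disks the boundary curves lying in small ends, and call the result $\Omega_1$. Attach collars to the $n$ remaining boundary curves and join them by $n-1$ bands. We get a surface $\Omega$ with connected boundary, to which we extend the metric arbitrarily. Items 2 and 4 are clear, the latter by Gauss--Bonnet.

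On $A=\Omega-\operatorname{int}\Omega_1$, solve $\Delta w=\varepsilon$ with $w=0$ on $\partial\Omega_1$ and $w=1$ on $\partial\Omega$. For small $\varepsilon>0$, the maximum principle and Hopf's lemma, applied to the solution for $\varepsilon=0$, show that $w>0$ off $\partial\Omega_1$ and that its outward derivative on $\partial\Omega$ is positive. Let $\psi$ be smooth and convex, with $\psi=0$ on $(-\infty,0]$ and $\psi'>0$ on $(0,\infty)$. Then $\rho=\psi(w)$, extended by zero to $\Omega_1$, is smooth, and $\Delta\rho>0$ on $\Omega-\Omega_1$.

Multiplying the metric by $e^{2s\rho}$ changes the curvature form to $(K-s\Delta\rho)\,dA$. For large $s$ its positive part has integral at most $1$ on $A$, and $\partial\Omega$ is strictly convex.
\end{proof}

Identify $\partial\Omega$ with the unit circle. Let $\mathbb{S}\cong\mathbb{S}^{2m-1}$ be the unit sphere in the space of trigonometric polynomials of degree at most $m$ without constant term. For a fixed $h>0$ and $f\in\mathbb{S}$, let $u_f$ be the solution on $\Omega$ with boundary values $hf$, translated so that $u_f(p)=0$. Then $u_{-f}=-u_f$, and by fact 3
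\begin{equation}\label{rado}
N(u_f;\operatorname{int}\Omega)\le m-\chi(\Omega).
\end{equation}

\begin{lem}\label{crude}
For every sufficiently large $L$ there is $h>0$ such that, for each $f\in\mathbb{S}$, the set $\{|u_f|\le L\}$ is contained in a region $R\subseteq\Omega$ with
$$
-\int_RK\,dA\le8\pi m+3-2\pi\chi(\Omega).
$$
\end{lem}
\begin{proof}
Write $u=u_f$ and $Y=a\,\nabla u/W$. Since $da/dq=-1/(qW)$ and $a\le1/q$, the minimal surface equation and (\ref{kappa}) give
$$
\dv Y=q\kappa,\qquad |Y|\le1,\qquad|\langle Y,\nabla u\rangle|\le1 .
$$
The first identity holds weakly across the critical points, as one sees on replacing $a$ by $\operatorname{arcsinh}(1/\sqrt{q^2+\varepsilon})$ and letting $\varepsilon\to0$. Let $\tau(t)=\int_{\{u=t\}}\kappa\,ds$. For a smooth function $\eta$, the coarea formula and the divergence theorem give
$$
\left|\int\eta(t)\tau(t)\,dt\right|=\left|\int_\Omega\eta(u)\dv Y\,dA\right|\le\sup|\eta'|\,\mbox{Area}(\Omega)+\sup|\eta|\,\mbox{Length}(\partial\Omega).
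$$
Take $\eta(t)=\eta_0(\pm t/L)/L$, where $\eta_0\ge0$ is supported in $(1,2)$ and has integral one. If $L$ is large, in terms of $\Omega$ alone, the right hand side is less than $1$. So there are $t_+\in(L,2L)$ and $t_-\in(-2L,-L)$, regular values of both $u$ and $u_{|\partial\Omega}$, with $\tau(t_+)<1$ and $\tau(t_-)>-1$. We take $R=\{t_-\le u\le t_+\}$.

The functions in the compact family $\mathbb{S}$ have finite level sets. Hence the length of $\{|hf-b|\le2L\}\subseteq\partial\Omega$ tends to zero as $h\to\infty$, uniformly in $f\in\mathbb{S}$ and $b\in\R$. We choose $h$ so that the geodesic curvature of $\partial\Omega$ has integral at most $1$ on each of these sets.

The region $R$ has at most $4m$ corners. By the maximum principle, each component of $U_+=\{u\ge t_+\}$ or $U_-=\{u\le t_-\}$ meets $\partial\Omega$, so $\chi(U_\pm)\le m$. Since the two level sets have non negative Euler characteristic, $\chi(R)\ge\chi(\Omega)-2m$. The Gauss--Bonnet formula now yields
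$$
-\int_RK\,dA\le-2\pi\chi(R)+\tau(t_+)-\tau(t_-)+1+4\pi m\le8\pi m+3-2\pi\chi(\Omega).\qedhere
$$
\end{proof}

\noindent{\it Proof of Theorem \ref{exist}.} Let $m=|Z|+k+1$, and choose $\ell_j$ such that $\alpha_j(\ell_j)$ is at distance greater than $T_j+1$ from $p$ in $\m$. Let $\Omega$ be given by Lemma \ref{omega} for a compact set containing the arcs $\alpha_j([0,\ell_j])$, the balls of radii $T_j+1$ about $p$, and the points within distance $3$ of $M_0$. Let $L,h$ be as in Lemma \ref{crude}.

Choose frames at the points of $Z$ and along each $\alpha_j$. On $\mathbb{S}\times I$, where $I=\prod_j[0,\ell_j]$, define the continuous maps
\begin{align*}
\Psi_1(f,t)&=\Big(\big(\nabla u_f(x)\big)_{x\in Z},\ \big(\nabla u_f(\alpha_j(t_j))\big)_{j},\ 0\Big)\in\R^{2m-1},\\
\Psi_2(f,t)&=\Big(d_{u_f}\big(p,\alpha_j(t_j)\big)-T_j\Big)_j\in\R^k .
\end{align*}
Then $\Psi_1$ is odd in $f$ and $\Psi_2$ is even in $f$. The $j$-th component of $\Psi_2$ is negative for $t_j=0$ and positive for $t_j=\ell_j$.

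We combine the usual proofs of the Borsuk--Ulam and Poincar\'e--Miranda theorems. The pair $\Psi=(\Psi_1,\Psi_2)$ is a section of a vector bundle of rank $2m-1+k$ over $\R P^{2m-1}\times I$. If $f_1,\dots,f_{2m}$ are the coefficients of $f$, the linear homotopy from $\Psi$ to the section $\big(f_1,\dots,f_{2m-1},(t_j-\ell_j/2)_j\big)$ has no zeros on the boundary. The latter section has exactly one zero, and it is non degenerate. By the homotopy invariance of the number of zeros modulo $2$, $\Psi$ has a zero. That is, some $u_f$ has vanishing gradient on $Z$ and satisfies all the conditions $(\alpha_j,T_j)$.

Do this for compact sets $Q_i$ exhausting $\m$ and for $L_i\to\infty$. We obtain solutions $u_i$ on surfaces $\Omega_i$, and regions $R_i\subseteq\Omega_i$. By Lemma \ref{compact}, a subsequence of their restrictions to $\operatorname{int}Q_i$ converges to a complete graph $(D,u)$ satisfying the same conditions. The $u_i$ and their gradients are uniformly bounded near $M_0$, and $\max_{\Omega_i^\flat}|u_i|=\max_{M_0}|u_i|$ by the maximum principle. So fact 1 gives $M^\flat\subseteq D$, and $u\in\G$.

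For large $i$ we have $\Omega_i^\flat\subseteq R_i$. By Lemmas \ref{omega} and \ref{crude},
$$
\int_{R_i-\Omega_i^\flat}K^-=-\int_{R_i}K+\int_{\Omega_i^\flat}K+\int_{R_i-\Omega_i^\flat}K^+
$$
is bounded independently of $i$. Every compact subset of $D-M^\flat$ lies in $R_i-\Omega_i^\flat$ for large $i$. Hence $u$ is of Scherk type.

It remains to get the precise bound. Choose the curves $c$ for $u$, and let $\Omega_i^c\subseteq\Omega_i^\flat$ be the compact region they bound. Integrating (\ref{bochner}) for $u_i$ over this region,
$$
\Phi_c(u_i)=-\int_{\Omega_i^c}K\,dA-2\pi N(u_i;\Omega_i^c).
$$
Now $\Phi_c(u_i)\to\Phi_c(u)$, and for large $i$ the function $u_i$ has at least $N(u;E_c)$ interior critical points outside $\Omega_i^c$. So (\ref{formula}) and (\ref{rado}) give
$$
\delta(u)\le m-\chi(\Omega_i)+\frac1{2\pi}\left(\int_{\Omega_i^\flat}K\,dA-\int_{M^\flat}K\,dA\right).
$$
By item 4 of Lemma \ref{omega}, the right hand side is $k+c_0$, with $c_0$ depending only on $\m$, $M_0$ and $Z$. \hfill$\square$

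\section{Adding a critical point.}

We do not know that the graph in Theorem \ref{exist} is unique, so we work with all such graphs at once. Given $(\alpha_1,T_1),\dots,(\alpha_k,T_k)$, let
$$
\Sc_k=\{u\in\G:\ \delta(u)\le k+c_0\ \mbox{ and $u$ satisfies $(\alpha_j,T_j)$ for }1\le j\le k\}.
$$
This set is not empty. We give $\G$ the distance $\max_{M_0}|u-v|$. The following result says that a distant critical point changes these graphs very little. It plays the role of the extension step in \cite{CR,GR}.

\begin{pro}\label{add}
The set $\Sc_k$ is compact. If $\Oc\subseteq\G$ is an open set containing $\Sc_k$ and $\alpha_{k+1}$ is an admissible path, then $\Sc_{k+1}\subseteq\Oc$ for all sufficiently large $T_{k+1}$.
\end{pro}

We first prove two lemmas.

\begin{lem}\label{metric}
$\G$ is a compact metric space, and convergence in $\G$ is convergence in the sense of Section 2.
\end{lem}
\begin{proof}
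Suppose that $(D,u),(D',u')\in\G$ agree on $M_0$. By unique continuation, they agree on the component $D''$ of $D\cap D'$ containing $M_0$. A point of $\partial D''\cap D$ would lie in $\partial D'$, and the gradient of $u'=u$ would be bounded near it in $D''$, contrary to Lemma \ref{boundary}. So $D''=D$, and likewise $D''=D'$. Thus we do have a distance.

By Lemma \ref{compact}, the choice of $Z$ and fact 1, every sequence in $\G$ has a subsequence converging, in the sense of Section 2, to an element of $\G$. Both claims follow.
\end{proof}

\begin{lem}\label{drop}
Let $u_i\to u$ in $\G$, with $\delta(u_i)\le A$. Then $\delta(u)\le A$. If, in addition, $u_i$ satisfies $(\alpha,T_i)$ for a fixed admissible path $\alpha$ and $T_i\to\infty$, then $\delta(u)\le A-1$.
\end{lem}
\begin{proof}
We have $\int_{D_i}K^-\le2\pi A+\int_\m K^+$, so $u$ is of Scherk type by Fatou's lemma. Curves $c$ chosen for $u$ also serve for $u_i$ when $i$ is large, and $\Phi_c(u_i)\to\Phi_c(u)$. Near the critical points of $u$ in $E_c$ there are $N(u;E_c)$ critical points of $u_i$. Hence (\ref{formula}) gives $\delta(u)\le A$.

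In the second case, $u_i$ has a critical point $y_i$ on $\alpha$ with $d_{u_i}(p,y_i)\to\infty$. These points leave every compact subset of $D$. Since $\alpha$ meets $M^\flat$ in a compact set, $y_i\in E_c$ for large $i$. So $N(u_i;E_c)\ge N(u;E_c)+1$, and (\ref{formula}) gives $\delta(u)\le A-1$.
\end{proof}

\noindent{\it Proof of Proposition \ref{add}.} The conditions $(\alpha_j,T_j)$ are closed, so $\Sc_k$ is compact by the two lemmas. If the second claim failed, there would be $u_i\in\G-\Oc$ with $\delta(u_i)\le k+1+c_0$, satisfying the first $k$ conditions and also $(\alpha_{k+1},T^{(i)})$, with $T^{(i)}\to\infty$. By Lemma \ref{drop}, a limit point of this sequence would belong to $\Sc_k-\Oc$, which is empty. \hfill$\square$

\section{Entire minimal graphs.}

We can now prove the result announced in the Introduction.

\begin{teo}\label{main}
Let $\m$ be a complete non compact orientable surface of finite topology with $\int_\m K^+dA<\infty$. Then $\m\times\R$ contains a parabolic entire minimal graph, which can be taken non constant if $\int_\m K^-dA=\infty$. Consequently, there is a harmonic diffeomorphism from a parabolic Riemann surface onto $\m$.

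If $\m$ is simply connected, in particular if $\m$ is any Hadamard surface, there is a harmonic diffeomorphism from $\C$ onto $\m$.
\end{teo}

If $\int_\m K^-<\infty$, then $\m$ is parabolic by Huber's theorem and we take $u=0$. So we keep the hypotheses and notation of Sections 3 and 4. The following lemma tells us which paths to use. We write $\gamma_v$ for the geodesic ray with unit initial vector $v$.

\begin{lem}\label{rays}
Let $(D,u)\in\G$ with $D\ne\m$. There is a non empty open set of unit vectors $v$ for which $\gamma_v$ is proper and eventually lies in $\m-D$.
\end{lem}
\begin{proof}
The closed set $\m-D$ is contained in the large ends. A geodesic arc in a large end is injective, since otherwise it would contain a simple loop, and dividing the loop at a smooth point would contradict (G).

Moreover, a geodesic ray in $\m-D$ is proper. If not, its velocity vectors accumulate at a unit vector based in $\m-D$. Let $J$ be a short geodesic segment in the end, orthogonal to that vector and centered at its base point. The ray crosses $J$ almost orthogonally at arbitrarily large times. The arc from one such crossing to the next intersection with $J$, together with a part of $J$, contradicts (G).

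By Lemma \ref{boundary}, $\m-D$ contains a complete geodesic $\gamma$, which is therefore a properly embedded line in a large end. So $\gamma$ bounds an open half-plane $H$ contained in this end. Since $D$ is connected, contains $M_0$ and misses $\gamma$, it is disjoint from $H$.

A geodesic which enters $H$ through $\gamma$ at an angle greater than $\pi/4$ never returns to $\gamma$, because its first return would contradict (G). So it remains in $H\subseteq\m-D$ and is proper. This applies to the geodesics of all unit vectors close to a normal to $\gamma$ pointing into $H$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} Among the unit vectors $v$ for which $\gamma_v$ is proper and eventually lies in a large end, choose a countable dense subset. Join $p$ to the initial point of each of these rays, to obtain countably many admissible paths. Let $\alpha_1,\alpha_2,\dots$ be a sequence in which each of them appears infinitely often.

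For $(D,u)\in\G$, let
$$
\capa(u)=\inf\left\{\int_D|d\xi|^2_{g_u}\,dA_{g_u}:\ \xi\in{\cal C}^\infty_c(D),\ \xi=1\mbox{ on }M_0\right\}.
$$
This function is upper semicontinuous on $\G$ by Lemma \ref{metric}, and it vanishes exactly on the parabolic graphs. By Lemma \ref{count}, it vanishes on every $\Sc_k$.

The compact set $\Sc_0$ does not contain the zero function. Let $\Oc_0\supseteq\Sc_0$ be an open set whose closure does not contain it either. Suppose that $T_1,\dots,T_k$ and an open set $\Oc_k\supseteq\Sc_k$ have been chosen. By Proposition \ref{add}, there is $T_{k+1}\ge k+1$ such that $\Sc_{k+1}\subseteq\Oc_k$. As $\Sc_{k+1}$ is compact, there is an open set $\Oc_{k+1}$ with
$$
\Sc_{k+1}\subseteq\Oc_{k+1}\subseteq\overline{\Oc_{k+1}}\subseteq\Oc_k\cap\left\{\capa<\frac1{k+1}\right\}.
$$

By Theorem \ref{exist} we can pick $u_k\in\Sc_k$ for every $k$. Let $(D,u)\in\G$ be a limit point of this sequence. It belongs to every $\overline{\Oc_k}$, so it is non constant and parabolic. It also satisfies $(\alpha_k,T_k)$ for every $k$.

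Assume that $D\ne\m$. By Lemma \ref{rays}, one of our paths $\alpha$ eventually lies in $\m-D$. Then $\alpha\cap D$ is contained in a compact subset of $\m$. The critical points of $u$ are isolated in $D$, and by Lemma \ref{boundary} they do not accumulate on $\partial D$. So only finitely many of them lie on $\alpha$. But $\alpha=\alpha_k$ for infinitely many $k$, and for each of these $k$ there is a critical point on $\alpha$ at distance $T_k\ge k$ from $p$ in the metric $g_u$. This contradiction shows that $D=\m$.

The vertical projection of the graph is the required harmonic diffeomorphism. If $\m$ is simply connected, the graph is conformally $\C$ by the uniformization theorem. \hfill$\square$\vspace{4mm}

The hypothesis on $K^+$ is optimal in the following sense.

\begin{teo}\label{sharp}
Let $\Lambda:[0,\infty)\to(0,\infty)$ be non decreasing and unbounded. There is a complete simply connected non compact surface $\m$ whose geodesic balls $B(r)$ about a fixed point satisfy
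$$
\int_{B(r)}K^+dA\le\Lambda(r)\qquad\mbox{for all }r>0,
$$
and such that no harmonic diffeomorphism from $\C$ onto $\m$ exists.
\end{teo}
\begin{proof}
We construct a metric $\lambda|dz|$ on the unit disk which has arbitrarily short loops around its end, and whose positive curvature lies mostly at the tips of long thin tubes.

Fix radii $0<r_0<r_1<\cdots$ tending to $1$, and $r_{j-1}<s_j<s_j'<b_j<r_j$. Put $\lambda_0=1$, $R_0=0$ and
$$
\lambda_j=\lambda_{j-1}e^{\rho_j-\omega_j},\qquad\omega_j=\tfrac12\log\left(|Q_j|^2+\varepsilon_j\right),\qquad Q_j(z)=1-(z/b_j)^{N_j}.
$$
The measure $\mu_j=\Delta\omega_j\,dx\,dy$ is positive, with mass $2\pi N_j$ on $\C$. At step $j$ we make the following choices, in this order.
\begin{enumerate}
\item $\rho_j$ is a smooth radial subharmonic function, zero for $|z|\le r_{j-1}$, such that $\lambda_{j-1}e^{\rho_j}\ge1/(s_j'-s_j)$ for $s_j\le|z|\le s_j'$.
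\item $N_j$ is so large that, for all small $\varepsilon_j>0$, the ${\cal C}^j$ norm of $\omega_j$ on $|z|\le s_j'$ is at most $2^{-j}$ and the circle $|z|=r_j$ has length less than $1/j$ for $\lambda_j|dz|$.
\item $R_j>R_{j-1}+1$ satisfies $\Lambda(R_j)\ge\Lambda(0)+2\pi(N_1+\dots+N_j)$.
\item $\varepsilon_j>0$ is small enough for item 2 and for (\ref{mass}) below.
\end{enumerate}
Then $\lambda=\lim\lambda_j$ is smooth and positive, and $|\log(\lambda/\lambda_j)|\le1$ for $|z|\le r_j$. Crossing any of the annuli $s_j\le|z|\le s_j'$ takes length at least $e^{-2}$, so the metric is complete. The lengths of the circles $|z|=r_j$ tend to zero. Also, $K^+dA\le\sum_j\mu_j$.

Near a zero $z_0$ of $Q_j$ we have $\lambda\ge c\,(|z-z_0|^2+\varepsilon_j)^{-1/2}$. Here the neighborhood and $c>0$ are independent of $\varepsilon_j$ and of the later choices. So there is $\eta>0$ such that, for all small $\varepsilon_j$, the Euclidean disks of radius $\eta$ about these zeros are disjoint from the ball $B(R_j)$ centered at the origin. As $\varepsilon_j\to0$, the mass of $\mu_j$ outside these disks tends to zero. Thus we can arrange that
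\begin{equation}\label{mass}
\mu_j(B(R_j))\le2^{-j}\Lambda(0).
\end{equation}
For $R_j\le r<R_{j+1}$ it follows that
$$
\int_{B(r)}K^+dA\le2\pi(N_1+\dots+N_j)+\Lambda(0)\le\Lambda(r).
$$

Suppose that $F:\C\to\m$ is a harmonic diffeomorphism, and let $\phi=(F^*g)^{2,0}$ be its Hopf differential, which is holomorphic. If $\phi=0$, then $F$ is conformal or anticonformal from $\C$ onto the disk, contrary to Liouville's theorem. So $\phi\ne0$. In a local coordinate $x+iy$ in which $\phi=(dx+i\,dy)^2$, we have $F^*g=(E+2)\,dx^2+(E-2)\,dy^2$ with $E\ge2$. Hence $F^*g\ge4\,dx^2$.

Let $J$ be a horizontal segment containing no zero of $\phi$, and let $|J|=\int_J|dx|$. For large $j$, the Jordan curve $\Gamma_j=F^{-1}(\{|z|=r_j\})$ surrounds $J$. For a holomorphic quadratic differential on $\C$, a vertical trajectory meets $J$ at most once, and each of its rays either ends at a zero or leaves every compact set \cite[\S\S14--15]{St}. So the vertical trajectories through all but countably many points of $J$ reach $\Gamma_j$, and they do so at distinct points. The length of $F(\Gamma_j)$ is therefore at least $2\int_{\Gamma_j}|dx|\ge2|J|$. This is absurd, since these lengths tend to zero.
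\end{proof}

\begin{no}\label{genus}
{\rm The first assertion of Theorem \ref{main} fails for infinite topology, even if $K\le0$. Repeat steps 1 and 2 above with $\omega_j=\frac12\log|Q_j|$. Then $\lambda$ behaves like $|z-z_0|^{-1/2}$ at the zeros $z_0$ of the $Q_j$, and $\log\lambda$ is subharmonic elsewhere. On the double cover of the disk branched at these zeros, we get a smooth complete metric with $K\le0$. This surface is not parabolic, since $z$ is a bounded holomorphic function on it. It is exhausted by compact domains $\Omega_j$ whose boundary lengths tend to zero. For an entire solution $u$, the divergence theorem applied to $\arctan(u)\,\nabla u/W$ gives
$$
\int_{\Omega_j}\frac{|\nabla u|^2}{(1+u^2)\,W}\,dA\le\frac\pi2\,\mbox{Length}(\partial\Omega_j)\longrightarrow0 .
$$
So every entire minimal graph is a horizontal slice, and none is parabolic.}
\end{no}

\begin{thebibliography}{HMW}

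\bibitem[ARS]{ARS} A. Aiolfi, J. Ripoll and M. Soret, The Dirichlet problem for the minimal hypersurface equation on arbitrary domains of a Riemannian manifold, {\it Manuscripta Math.} {\bf 149} (2016), 71--81.

\bibitem[CR]{CR} P. Collin and H. Rosenberg, Construction of harmonic diffeomorphisms and minimal graphs, {\it Ann. of Math.} {\bf 172} (2010), 1879--1906.

\bibitem[GR]{GR} J. A. G\'alvez and H. Rosenberg, Minimal surfaces and harmonic diffeomorphisms from the complex plane onto certain Hadamard surfaces, {\it Amer. J. Math.} {\bf 132} (2010), 1249--1273; arXiv:0807.0997.

\bibitem[HMW]{HMW} D. Hoffman, F. Mart\'{\i}n and B. White, Morse--Rad\'o theory for minimal surfaces, {\it J. London Math. Soc.} {\bf 108} (2023); arXiv:2204.02024.

\bibitem[H]{H} A. Huber, On subharmonic functions and differential geometry in the large, {\it Comment. Math. Helv.} {\bf 32} (1957), 13--72.

\bibitem[MRR]{MRR} L. Mazet, M. Rodr\'{\i}guez and H. Rosenberg, Minimal graphs over Riemannian surfaces and harmonic diffeomorphisms, {\it Amer. J. Math.} {\bf 141} (2019); arXiv:1607.05061.

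\bibitem[S]{S} R. Schoen, Estimates for stable minimal surfaces in three dimensional manifolds, in {\it Seminar on Minimal Submanifolds}, Ann. of Math. Stud. {\bf 103}, Princeton Univ. Press, 1983, 111--126.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, On univalent harmonic maps between surfaces, {\it Invent. Math.} {\bf 44} (1978), 265--278.

\bibitem[Sp]{Sp} J. Spruck, Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\R$, {\it Pure Appl. Math. Q.} {\bf 3} (2007), 785--800.

\bibitem[St]{St} K. Strebel, {\it Quadratic Differentials}, Springer, 1984.

\end{thebibliography}

\end{document}
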